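# Unconditional uniqueness and regularity for two-dimensional density-dependent liquid crystal flow with arbitrary vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the density-dependent Ginzburg–Landau model of nematic liquid crystals in a bounded planar domain. For every bounded nonnegative density and all finite-energy data with $H^{3/2}$ anchoring, there is exactly one weak solution. No energy inequality is assumed, and there is no condition on the vacuum set. The solution is strong for positive times and satisfies the energy equality. It is classical if the initial density is Hölder continuous. As a special case we obtain uniqueness of Lions' weak solutions of the two-dimensional inhomogeneous Navier–Stokes equations with constant viscosity and arbitrary vacuum in bounded domains.

## 1. Introduction

### 1.1 Results

Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain. For $d\in\mathbb R^m$ put $F(d)=\frac\kappa4(|d|^2-1)^2$ and $f=\nabla F$, where $\kappa\ge0$. We study

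$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho u)=0,\qquad \operatorname{div}u=0,\\
&(\rho u)_t+\operatorname{div}(\rho u\otimes u)-\Delta u+\nabla p=-\operatorname{div}\big((\nabla d)^T\nabla d\big),\\
&d_t+u\cdot\nabla d=\Delta d-f(d),
\end{aligned}\tag{1.1}
$$

with $u=0$ and $d=d_0$ on $\partial\Omega$. The initial data satisfy

$$
0\le\rho_0\in L^\infty,\qquad \rho u|_{t=0}=\sqrt{\rho_0}\,v_0,\quad v_0\in L^2,\qquad d_0\in H^1,\quad d_0|_{\partial\Omega}\in H^{3/2}.\tag{1.2}
$$

Let $d_*\in H^2$ be the harmonic extension of $d_0|_{\partial\Omega}$. We write $\|\cdot\|_r$ for the $L^r(\Omega)$ norm, $\|\cdot\|=\|\cdot\|_2$ and $Q=\Omega\times(0,T)$. The spaces $H$ and $V$ are the closures in $L^2$ and $H^1$ of the divergence-free fields in $C_c^\infty(\Omega)$. The norm on $V$ is $\|\nabla\cdot\|$. In mixed spaces such as $L^2H^2$, the time exponent comes first.

**Definition.** A *weak solution* on $(0,T)$ is a triple with

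$$
0\le\rho\in L^\infty(Q),\quad \sqrt\rho\,u\in L^\infty L^2,\quad u\in L^2V,\quad d-d_*\in L^\infty H^1_0\cap L^2H^2,
$$

such that the continuity equation holds in distributions with datum $\rho_0$, the director equation holds a.e. with $d(0)=d_0$, and

$$
\iint_Q-\rho u\cdot(\varphi_t+u\cdot\nabla\varphi)+\big(\nabla u-(\nabla d)^T\nabla d\big):\nabla\varphi=\int\sqrt{\rho_0}\,v_0\cdot\varphi(0)\tag{1.3}
$$

for all divergence-free $\varphi\in C_c^\infty(\Omega\times[0,T))$.

The director equation gives $d_t\in L^2L^{3/2}$, so $d\in C([0,T];L^2)$. The definition contains no energy inequality.

**Theorem 1.** *For all data (1.2) and every $T>0$, there is exactly one weak solution on $(0,T)$.*

To describe this solution, put $\dot u=u_t+u\cdot\nabla u$, $h=\Delta d-f(d)$ and

$$E(t)=\int\tfrac12\rho|u|^2+\tfrac12|\nabla d|^2+F(d).$$

Let $\Pi$ be the orthogonal projection of $L^2$ onto the closure of $\sqrt{\rho_0}\,V$. If $v_0=\sqrt{\rho_0}\,u_0$ with $u_0\in H$, then $\Pi v_0=v_0$.

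**Theorem 2.** *The weak solution has the following properties.*

*(a) For $0<\tau<T$ and $r<\infty$, we have $u\in L^\infty(\tau,T;W^{2,r})$ and $\dot u,d,h\in L^\infty(\tau,T;H^2)$. The functions $u,\nabla u,u_t$ are Hölder continuous on $\overline\Omega\times[\tau,T]$.*

*(b) As $t\to0$, $\sqrt\rho\,u\to\Pi v_0$ in $L^2$ and $d\to d_0$ in $H^1$. For all $t>0$,*

$$E(t)+\int_0^t\big(\|\nabla u\|^2+\|h\|^2\big)=\tfrac12\|\Pi v_0\|^2+\int\tfrac12|\nabla d_0|^2+F(d_0).$$

*(c) If $\rho_0\in C^\alpha(\overline\Omega)$ with $0<\alpha<1$, then $\rho\in L^\infty(0,T;C^\beta(\overline\Omega))$ for every $\beta<\alpha$. The solution is then classical: $u_t,\nabla^2u,\nabla p,d_t,\nabla^2d$ are locally Hölder continuous in $Q$.*

*(d) If $\rho_0\in C^1(\Omega)$, $v_0=\sqrt{\rho_0}\,u_0$ with $u_0\in V$, and $d_0\in H^2$, then the solution is classical and $\rho\in C^1(Q)$.*

Taking $\kappa=0$ and $d_0=0$ forces $d\equiv0$, which gives the following.

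**Corollary 3.** *The inhomogeneous incompressible Navier–Stokes equations in $\Omega$, with constant viscosity and no-slip condition, have exactly one weak solution for every $0\le\rho_0\in L^\infty$ and every initial momentum of finite kinetic energy.*

The choice $m=1$, $\kappa=0$ gives the same result for inhomogeneous resistive magnetohydrodynamics, written for the flux function of the field $\nabla^\perp d$.

### 1.2 Previous results and what is new

Lin and Liu [LL] treated (1.1) with constant density. Weak solutions with variable density and vacuum were constructed by Jiang and Tan [JT]; see also the references in [DQS].

Dai, Qing and Schonbek [DQS] obtained global classical solutions in two dimensions for $\rho_0\in C^1$ with $\inf\rho_0>0$, $u_0\in H^1$ and $d_0\in H^2$. For $C^{2+\alpha}$ velocity and director data, they proved uniqueness among weak solutions satisfying the energy inequality. Later work on variable-density nematics largely concerns the model with $|d|=1$, either with regular data [WD, Li, LW] or with small data and bounded density away from vacuum [DA].

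The strongest uniqueness results that I know for rough densities concern the Navier–Stokes subsystem. In all of them $\rho_0$ is bounded.

| Reference | Domain | Density | $u_0$ | Uniqueness class |
|---|---|---|---|---|
| Danchin–Mucha [DM] | bounded, torus | any $\rho_0\ge0$ | $H^1$ | strong solutions |
| Hao–Shao–Wei–Zhang [H1] | $\mathbb R^2$ | vacuum under structural conditions | $H^1$ | Lions' weak solutions |
| Hao–Shao–Wei–Zhang [H2], Škondrić [Sk] | $\mathbb R^2$ | $\inf\rho_0>0$ | $L^2$ | energy inequality |
| Violini [Vi] | $\mathbb R^2$ | indicator of a bounded Lipschitz domain | $L^2$ | "immediately strong" solutions |
| Wang [Wa] | bounded | $\inf\rho_0>0$ | $L^2$ | energy inequality |

Wang also constructs solutions with vacuum and $L^2$ velocity that are regular for $t>0$. That paper records uniqueness of Lions' solutions [Lio] with general vacuum as a longstanding open problem.

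Theorem 1 settles this problem in bounded planar domains, and does so for the coupled system (1.1). It also dispenses with the energy inequality and with square integrability of the initial velocity. Theorem 2(d) is the two-dimensional theorem of [DQS] without the lower bound on the density. Theorem 2(c) gives classical solutions from finite-energy data. We make no claim in three dimensions.

### 1.3 Method

In the presence of vacuum, the weighted Ladyzhenskaya inequality loses a logarithm [De]. The energy of the difference of two solutions then satisfies, roughly, $\mathcal E'\le a(t)\log(1/t)\,\mathcal E$ with $a\in L^1$. This does not force $\mathcal E=0$.

The main new step is Lemma 5. It shows that the linear momentum equation satisfies an energy estimate with the *vanishing* weight $t^{1/2}$, for every bounded density and every $L^2V$ drift. The weighted energy $z$ of the difference is a priori $O(t^{1/4})$. Hence $\log(1/t)\lesssim\log(1/z)$, and Osgood's lemma applies. The director costs a further $\log\log$ factor, which is still admissible.

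Several ingredients are borrowed. Estimates on material derivatives, and negative norms for the density difference, go back to Hoff [Ho1, Ho2]. The div–curl treatment of the pressure is used in [LSZ, H1, Wa]. The linear equation with frozen $(\rho,u)$ is exploited in [PZZ, Da]. A double-logarithmic Osgood argument for constant-density liquid crystals appears in [DW].

## 2. Tools

Our conventions are $(\nabla v)_{ij}=\partial_jv_i$, $(\operatorname{div}S)_i=\partial_jS_{ij}$ and $J(b,v)=\operatorname{tr}(\nabla b\nabla v)$. We use the following standard facts.

**Stokes estimate** [Ga, §IV.6]. Suppose $-\Delta v+\nabla\pi=g$, $v|_{\partial\Omega}=0$ and $\int\pi=0$. Then, for $1<r<\infty$,

$$\|v\|_{W^{2,r}}+\|\pi\|_{W^{1,r}}\lesssim\|g\|_r+\|\operatorname{div}v\|_{W^{1,r}}.$$

**Transport** [DL; Lio, Ch. 2]. For $b\in L^2V$ and $0\le\rho_0\le M$, the continuity equation has a unique bounded solution. It satisfies $0\le\rho\le M$ and lies in $C([0,T];L^r)$ for $r<\infty$. If the velocities converge in $L^2V$ and the data converge boundedly a.e., then the solutions converge in these spaces.

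**Interpolation.** We have $\|g\|_\infty^2\lesssim\|g\|\|g\|_{H^2}$. With $C$ independent of $r\in[2,\infty)$ [Oz],

$$\|g\|_r\le C\sqrt r\,\|g\|^{2/r}\|g\|_{H^1}^{1-2/r}.\tag{2.1}$$

Interpolating between $L^2$ and $L^6$ gives, for bounded $\rho\ge0$ and $v\in H^1_0$,

$$\|\rho v\|_3^2\lesssim\|\sqrt\rho\,v\|\|\nabla v\|.\tag{2.2}$$

**Div–curl estimate.** For $b\in V$, $v\in H^1_0$ and $\pi\in H^1$,

$$\Big|\int\pi J(b,v)\Big|\lesssim\|\nabla\pi\|\|\nabla b\|\|\nabla v\|.\tag{2.3}$$

Indeed, after extension by zero, $J=\sum_i\partial_ib\cdot\nabla v_i$ has Hardy norm $\lesssim\|\nabla b\|\|\nabla v\|$ by [CLMS]. Pair it with an extension of $\pi$ minus its mean, using $H^1(\mathbb R^2)\subset BMO$.

**Osgood's lemma** [BCD, Lemma 3.4]. Let $\omega$ be continuous, nondecreasing and positive away from $0$, with $\int_{0+}dz/\omega(z)=\infty$. Let $0\le a\in L^1$. If $z\ge0$ is bounded and $z(t)\le\int_0^ta\,\omega(z)$ a.e., then $z=0$ a.e.

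We also need two logarithmic inequalities. The second is that of Brezis and Wainger [BW].

**Lemma 4.** *With $C$ independent of $r\ge4$,*

$$\|gk\|^2\le C\big(r\|g\|_{H^1}^2\|k\|^2+e^{-r}\|g\|^2\|k\|_{H^1}^2\big),\tag{2.4}$$

$$\|g\|_\infty^2\le C\big(r\|g\|_{H^1}^2+e^{-r}\|g\|_{W^{1,3}}^2\big).\tag{2.5}$$

*Proof.* Put $A=\|g\|_{H^1}^2\|k\|^2$ and $B=\|g\|^2\|k\|_{H^1}^2$. By (2.1) and Young's inequality,

$$\|gk\|^2\le\|g\|_r^2\|k\|_{2r/(r-2)}^2\le CrA^{1-2/r}B^{2/r}\le Ce^4r\,(A+e^{-2r}B).$$

This gives (2.4). Averaging over $\Omega\cap B_\lambda(x)$ and using Morrey's inequality gives

$$|g(x)|\lesssim\lambda^{-2/r}\|g\|_r+\lambda^{1/3}\|g\|_{W^{1,3}}.$$

Take $\lambda=e^{-3r/2}$ and use (2.1) to obtain (2.5). ∎

## 3. Two linear estimates with vanishing weights

**Lemma 5.** *Let $b\in L^2V$, and let $0\le\rho\le M$ solve $\rho_t+\operatorname{div}(\rho b)=0$. Suppose that $w\in L^2V$, $t^{1/4}G\in L^2V'$ and*

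$$\iint_Q-\rho w\cdot(\varphi_t+b\cdot\nabla\varphi)+\nabla w:\nabla\varphi=\int_0^T\langle G,\varphi\rangle\tag{3.1}$$

*for all divergence-free $\varphi\in C_c^\infty(\Omega\times[0,T))$. Then, for every $\tau\le T$,*

$$\operatorname*{ess\,sup}_{t<\tau}t^{1/2}\|\sqrt\rho\,w\|^2+\int_0^\tau\big(t^{-1/2}\|\sqrt\rho\,w\|^2+t^{1/2}\|\nabla w\|^2\big)\le C\int_0^\tau t^{1/2}\|G\|_{V'}^2.\tag{3.2}$$

*The constant depends only on $\Omega$, $M$ and a bound for $\|b\|_{L^2V}$.*

*Proof.* In Steps 1 and 2 we assume that $b$ and $\rho$ are smooth and that $\rho>0$ on $\overline Q$. Put $D_b=\partial_t+b\cdot\nabla$. For data in $V$ and sources in $L^2(Q)$, Galerkin's method gives unique solutions of the forward and backward problems below in $H^1L^2\cap L^2H^2\cap C([0,T];V)$. No constant will depend on $\min\rho$.

**Step 1: the backward problem.** Let

$$-\rho D_b\varphi-\Delta\varphi+\nabla\pi=\rho k,\qquad\varphi(t)\in V.\tag{3.3}$$

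Multiplying by $-D_b\varphi$ gives

$$-\frac12\frac d{dt}\|\nabla\varphi\|^2+\|\sqrt\rho\,D_b\varphi\|^2=\int\nabla\varphi:(\nabla\varphi\nabla b)-\int\pi J(b,\varphi)-\int\rho k\cdot D_b\varphi.$$

By (2.1), (2.3) and the Stokes estimate, the first two integrals are bounded by

$$C\|\nabla b\|\|\nabla\varphi\|\big(\|\varphi\|_{H^2}+\|\nabla\pi\|\big)\lesssim\|\nabla b\|\|\nabla\varphi\|\big(\|\sqrt\rho\,D_b\varphi\|+\|\sqrt\rho\,k\|\big).$$

Young's and Gronwall's inequalities yield, for $s\le s'$,

$$\|\nabla\varphi(s)\|^2+\int_s^{s'}\|\sqrt\rho\,D_b\varphi\|^2\lesssim\|\nabla\varphi(s')\|^2+\int_s^{s'}\|\sqrt\rho\,k\|^2.\tag{3.4}$$

**Step 2: the forward problem.** Let $\rho D_bw-\Delta w+\nabla q=G\in L^2(Q)$ with $w(0)=0$. Fix $t$, and solve (3.3) on $(0,t)$ with $k=0$ and $\varphi(t)=w(t)$. Put $A=\|\sqrt\rho\,w(t)\|^2$.

The energy identity for $\varphi$ gives $\int_0^t\|\nabla\varphi\|^2\le A/2$. Averaging (3.4) over $s'\in(t/2,t)$ gives $\|\nabla\varphi(s)\|^2\lesssim A/t$ for $s\le t/2$. Hence

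$$\int_0^t(t/s)^{3/4}\|\nabla\varphi(s)\|^2ds\lesssim A.$$

By duality, $A=\int_0^t\langle G,\varphi\rangle$. The Cauchy–Schwarz inequality now gives

$$\|\sqrt\rho\,w(t)\|^2\lesssim\int_0^t(s/t)^{3/4}\|G(s)\|_{V'}^2\,ds.$$

This bounds the first term of (3.2). By Fubini's theorem and $\int_s^\infty t^{-5/4}dt=4s^{-1/4}$, it also bounds the second. The third is then bounded by integrating the energy inequality

$$\big(t^{1/2}\|\sqrt\rho\,w\|^2\big)'+t^{1/2}\|\nabla w\|^2\le\tfrac12t^{-1/2}\|\sqrt\rho\,w\|^2+t^{1/2}\|G\|_{V'}^2.$$

**Step 3: rough coefficients.** We have $G\in L^1V'$ and $\rho w\otimes b\in L^1L^2$. By density, (3.1) therefore holds for all $\varphi\in H^1L^2\cap C([0,T];V)$ with $\varphi(T)=0$.

Choose smooth $b_n\to b$ in $L^2V$. Choose smooth densities $0\le\tilde\rho_n\le M$, transported by $b_n$, with $\tilde\rho_n\to\rho$ a.e. Set

$$\varepsilon_n=\tfrac1n+\|(\tilde\rho_n-\rho)w\|_{L^2(Q)},\qquad\rho_n=\tilde\rho_n+\varepsilon_n.$$

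Then $\varepsilon_n\to0$ by dominated convergence, and

$$\big\|(\rho_n-\rho)w/\sqrt{\rho_n}\big\|_{L^2(Q)}\le\sqrt{\varepsilon_n}\,\big(1+\|w\|_{L^2(Q)}\big)\to0.\tag{3.5}$$

Choose $G_n\in L^2(Q)$ with $t^{1/4}(G_n-G)\to0$ in $L^2V'$. Let $w_n$ be the solution from Step 2 for $(\rho_n,b_n,G_n)$.

Given $k\in C_c^\infty(Q)$, let $\varphi_n$ solve (3.3) for $(\rho_n,b_n)$ with $\varphi_n(T)=0$. Then $\iint\rho_nw_n\cdot k=\int\langle G_n,\varphi_n\rangle$. Multiplying the equation for $\varphi_n$ by $w$ and using (3.1), we find

$$\iint\rho_n(w-w_n)\cdot k=\int\langle G-G_n,\varphi_n\rangle+\iint(\rho-\rho_n)w\cdot D_{b_n}\varphi_n+\iint\rho w\cdot\big((b-b_n)\cdot\nabla\varphi_n\big).$$

By (3.4), $\varphi_n$ is bounded in $L^\infty V$ and $\sqrt{\rho_n}D_{b_n}\varphi_n$ is bounded in $L^2(Q)$. The three terms on the right tend to zero: the first because $G_n\to G$ in $L^1V'$, the second by (3.5), and the third because $w\in L^2L^4$ and $b_n\to b$ in $L^2L^4$. Thus $\rho_nw_n\to\rho w$ in distributions.

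By Step 2, a subsequence of $t^{1/4}w_n$ converges weakly in $L^2V$ to some $t^{1/4}\tilde w$. The limit satisfies (3.2) and $\rho\tilde w=\rho w$. It also satisfies (3.1) for test functions vanishing near $t=0$. Subtracting the two equations leaves $\iint\nabla(w-\tilde w):\nabla\varphi=0$ for all such $\varphi$. Hence $w=\tilde w$. ∎

From now on,

$$\ell(t)=4+\log(T/t),\qquad\mu(t)=t^{1/2}/\ell(t).$$

Note that $e^{-\ell}\lesssim t$ and $0<\mu'\le3\mu/(4t)$.

**Lemma 6.** *Let $b\in L^2V$ and $\int_0^T\mu\|g\|^2<\infty$. Let $\eta\in L^\infty H^1_0\cap C([0,T];L^2)$ solve $\eta_t+b\cdot\nabla\eta-\Delta\eta=g$ with $\eta(0)=0$. Then, for $\tau\le T$,*

$$\operatorname*{ess\,sup}_{t<\tau}\mu\|\nabla\eta\|^2+\int_0^\tau\mu\|\Delta\eta\|^2\le C\int_0^\tau\mu\|g\|^2,$$

*where $C$ depends only on $\Omega$ and $\|b\|_{L^2V}$.*

*Proof.* Put $\gamma(t)=\int_0^t\|g\|$. Since $\int_0^t\mu^{-1}\le4t/\mu(t)$, we have $\mu\gamma^2/t\to0$ as $t\to0$. Also

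$$(\mu\gamma^2/t)'\le-\frac{\mu\gamma^2}{4t^2}+\frac{2\mu\gamma\|g\|}t\le-\frac{\mu\gamma^2}{8t^2}+8\mu\|g\|^2.$$

This proves the Hardy inequality $\int_0^\tau\mu\gamma^2/t^2\le64\int_0^\tau\mu\|g\|^2$.

Consider Galerkin approximations of the equation in the Dirichlet eigenfunctions, still denoted by $\eta$. Testing with $\eta$ gives $\|\eta\|\le\gamma$. Integration by parts and (2.1) give $|\int(b\cdot\nabla\eta)\cdot\Delta\eta|\lesssim\|\nabla b\|\|\nabla\eta\|\|\Delta\eta\|$. Testing with $-\Delta\eta$ therefore yields

$$\tfrac d{dt}\|\nabla\eta\|^2+\|\Delta\eta\|^2\le C\|\nabla b\|^2\|\nabla\eta\|^2+C\|g\|^2.$$

Multiply by $\mu$ and use

$$\mu'\|\nabla\eta\|^2\le\frac\mu t\gamma\|\Delta\eta\|\le\frac\mu2\|\Delta\eta\|^2+\frac{\mu\gamma^2}{2t^2}.$$

The Hardy and Gronwall inequalities give the claimed estimate for the approximations, and hence for a limit solution $\tilde\eta$.

The difference $\eta-\tilde\eta$ solves the homogeneous equation. Away from $t=0$ it lies in $L^\infty H^1_0$, so its time derivative lies in $L^2H^{-1}$ there. Testing with the difference shows that its $L^2$ norm is nonincreasing. This norm tends to zero as $t\to0$, so $\eta=\tilde\eta$. ∎

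## 4. Construction of a regular solution

Put $D=\partial_t+u\cdot\nabla$ and $\mathcal LS=DS-S(\nabla u)^T$. Since $\operatorname{div}u=0$,

$$D\nabla g=\nabla Dg-\nabla g\nabla u,\qquad D\operatorname{div}S=\operatorname{div}\mathcal LS.$$

Let $\sigma=(\nabla d)^T\nabla d-\frac12|\nabla d|^2I$, so that $\operatorname{div}\sigma=(\nabla d)^T\Delta d$. Let $P=p+\frac12|\nabla d|^2$, normalized to have mean zero. A smooth solution satisfies $D\rho=0$, $Dd=h$ and

$$\rho\dot u=\operatorname{div}S,\qquad S=\nabla u-PI-\sigma,\tag{4.1}$$

$$Dh=\Delta h+R_0,\qquad R_0=-\operatorname{div}\big(\nabla d\,(\nabla u+\nabla u^T)\big)-f'(d)h.\tag{4.2}$$

The functions $u$, $h$ and all their material derivatives vanish on $\partial\Omega$. A traceless $2\times2$ matrix has traceless cube, so

$$\operatorname{div}\dot u=J(u,u),\qquad DJ(u,u)=2J(u,\dot u).\tag{4.3}$$

Define

$$X=1+\|\nabla u\|^2+\|h\|^2,\qquad Y=X^2+\|\sqrt\rho\,\dot u\|^2+\|\nabla h\|^2.$$

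### 4.1 A priori estimates

In this subsection the solution is smooth on $\overline Q$. Constants depend only on $\Omega,T,\kappa,m$ and on bounds for $\|\rho_0\|_\infty$, $\|d_*\|_{H^2}$ and $E(0)$.

**Lemma 7.** *We have $\int_0^TY\le CX(0)$ and*

$$\sup_{t\le T}\,(tX+t^2Y)+\int_0^T\Big(X+tY+t^2\big(\|\nabla\dot u\|^2+\|Dh\|^2+\|u\|_{W^{2,3}}^2\big)\Big)\le C.\tag{4.4}$$

*Proof.* The energy identity $E'+\|\nabla u\|^2+\|h\|^2=0$ gives $\int_0^TX\lesssim1$ and $\|d\|_{H^1}\lesssim1$. In particular, polynomials in $d$ are bounded in every $L^r$, $r<\infty$. Elliptic regularity and interpolation give

$$\|d\|_{H^2}\lesssim1+\|h\|,\qquad\|\nabla d\|_r^2\lesssim X^{1-2/r},\qquad\|d-d_*\|_{H^3}^2\lesssim Y,\qquad\|\nabla(d-d_*)\|_\infty^2\lesssim Y^{1/2}.$$

Thus $\|\operatorname{div}\sigma\|^2\lesssim XY^{1/2}$ and $\|\operatorname{div}\sigma\|_3^2\lesssim XY^{2/3}$. Recall that $1\le X\le Y^{1/2}$. The Stokes estimate and (2.2) yield

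$$\|u\|_{H^2}^2+\|P\|_{H^1}^2\lesssim Y,\qquad\|\nabla u\|_4^4\lesssim XY,\qquad\|u\|_{W^{2,3}}^2\lesssim Y^{1/2}\|\nabla\dot u\|+Y^{3/2}.\tag{4.5}$$

**First order.** Multiplying (4.1) by $\dot u$ gives

$$\frac d{dt}\int\big(\tfrac12|\nabla u|^2-\sigma:\nabla u\big)+\|\sqrt\rho\,\dot u\|^2=\int PJ(u,u)-\int(\nabla u-\sigma):(\nabla u\nabla u)-\int D\sigma:\nabla u.$$

Here $|D\sigma|\lesssim|\nabla h||\nabla d|+|\nabla u||\nabla d|^2$. By (2.3) and (4.5), the right side is at most a constant times

$$XY^{1/2}+\big(\|\nabla u\|+\|\nabla d\|_4^2\big)\|\nabla u\|_4^2+\|\nabla h\|\|\nabla d\|_4\|\nabla u\|_4\lesssim X^{1/2}Y^{3/4}.$$

Multiplying (4.2) by $h$ and using $f'\ge-\kappa I$ gives

$$\tfrac12\tfrac d{dt}\|h\|^2+\|\nabla h\|^2\le2\|\nabla h\|\|\nabla d\|_4\|\nabla u\|_4+\kappa\|h\|^2.\tag{4.6}$$

This right side is also $O(X^{1/2}Y^{3/4})$.

Since $|\int\sigma:\nabla u|\lesssim(1+\|h\|)\|\nabla u\|$, the quantity

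$$\tilde X=\int\big(\tfrac12|\nabla u|^2-\sigma:\nabla u\big)+K(1+\|h\|^2)$$

is comparable to $X$ for large $K$. By Young's inequality, $\tilde X'+cY\le CX\tilde X$. Gronwall's inequality, without and with the weight $t$, gives

$$\int_0^TY\lesssim X(0),\qquad\sup_{t\le T}tX+\int_0^TtY\lesssim1.$$

**Second order.** Applying $D$ to (4.1) gives

$$\rho D\dot u=\operatorname{div}\mathcal LS,\qquad\mathcal LS=\nabla\dot u-(DP)I+P\nabla u^T+R_1,\tag{4.7}$$

where $|R_1|\lesssim|\nabla u|^2+|\nabla d|^4+|\nabla h||\nabla d|$. Multiplying by $\dot u$ and using (4.3), we get

$$\frac d{dt}\Big(\tfrac12\|\sqrt\rho\,\dot u\|^2-\int PJ(u,u)\Big)+\|\nabla\dot u\|^2=-3\int PJ(u,\dot u)-\int R_1:\nabla\dot u.$$

By (2.3), the right side is $\lesssim\big((XY)^{1/2}+\|R_1\|\big)\|\nabla\dot u\|$. Multiplying (4.2) by $-\Delta h$ gives

$$\tfrac12\tfrac d{dt}\|\nabla h\|^2+\|\Delta h\|^2\le\|\nabla u\|\|\nabla h\|_4^2+\|R_0\|\|\Delta h\|\lesssim\big((XY)^{1/2}+\|R_0\|\big)\|\Delta h\|.$$

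The remainders satisfy

$$\|R_1\|^2\lesssim Y^{3/2}+(XY)^{1/2}\|\Delta h\|,\qquad\|R_0\|^2\lesssim\|u\|_{W^{2,3}}^2+Y^{3/2}.\tag{4.8}$$

For $R_0$, split $d=d_*+(d-d_*)$ in the divergence term. The first part contributes $\|u\|_{W^{2,3}}^2\|d_*\|_{H^2}^2$. The second contributes

$$\|\nabla^2u\|^2\|\nabla(d-d_*)\|_\infty^2+\|\nabla u\|_4^2\|\nabla^2(d-d_*)\|_4^2\lesssim Y^{3/2}.$$

Since $|\int PJ(u,u)|\lesssim XY^{1/2}$, the quantity

$$\tilde Y=\tfrac12\|\sqrt\rho\,\dot u\|^2+\tfrac12\|\nabla h\|^2-\int PJ(u,u)+K'\tilde X^2$$

is comparable to $Y$ for large $K'$. Combining these estimates with (4.5), $(\tilde X^2)'\le CX^3$ and Young's inequality gives

$$\tilde Y'+c\big(\|\nabla\dot u\|^2+\|\Delta h\|^2\big)\le CY^{3/2}.$$

Consequently

$$(t^2\tilde Y)'+ct^2\big(\|\nabla\dot u\|^2+\|\Delta h\|^2\big)\le C\,tY\,(1+t^2\tilde Y).$$

As $tY$ is bounded in $L^1$, Gronwall's inequality bounds $t^2Y$ and the weighted dissipation. Then $t^2Y^{3/2}\lesssim tY$, and (4.2), (4.5) and (4.8) give the remaining terms of (4.4). ∎

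Write $\ddot u=D\dot u$ and $\dot h=Dh$.

**Lemma 8.** *For $0<2\tau<T$ and $r<\infty$,*

$$\sup_{[2\tau,T]}\big(\|u\|_{W^{2,r}}+\|\dot u\|_{H^2}+\|h\|_{H^2}+\|\dot h\|\big)+\int_{2\tau}^T\|\nabla\ddot u\|^2\le C_{\tau,r}.$$

*Proof.* We work on $[\tau,T]$, and constants may depend on $\tau$ and $r$. By Lemma 7, $u$ and $d$ are bounded in $H^2$, and $\nabla u,P,\nabla d,\Delta d,h$ are bounded in every $L^r$. Put $\Lambda=1+\|\nabla\dot u\|+\|\dot h\|$, so that $\int_\tau^T\Lambda^2\lesssim1$. Equations (4.1) and (4.2) give

$$\|u\|_{W^{2,r}}+\|P\|_{W^{1,r}}+\|h\|_{H^2}\lesssim\Lambda.\tag{4.9}$$

By (4.3), $\operatorname{div}\ddot u=3J(u,\dot u)$. Hence $\psi=\ddot u-\zeta$ lies in $V$, where $\zeta=3\dot u\cdot\nabla u$. Set

$$\Psi=1+\|\nabla\dot u\|^2+\|\sqrt\rho\,\psi\|^2+\|\nabla\dot h\|^2,\qquad Z=\|\nabla\ddot u\|^2+\|\Delta\dot h\|^2.$$

Since $\|\zeta\|\lesssim\Lambda$, we have $\Lambda^2+\|\sqrt\rho\,\ddot u\|^2\lesssim\Psi$.

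Equation (4.7) can be written as

$$-\Delta\dot u+\nabla DP=-\rho\ddot u-(D\nabla d)^T\Delta d-(\nabla d)^T\big(\dot h+f'(d)h\big)+O\big(|\nabla u|(|\nabla^2u|+|\nabla P|)\big).$$

All terms on the right except the first are $O(\Psi^{1/2})$ in $L^3$. Also $\|\operatorname{div}\dot u\|_{W^{1,3}}\lesssim\Lambda$. The Stokes estimate and (2.2) give

$$\|\dot u\|_{H^2}^2+\|DP\|_{H^1}^2\lesssim\Psi,\qquad\|\dot u\|_{W^{2,3}}^2\lesssim\Psi+(\Psi Z)^{1/2}.\tag{4.10}$$

In particular, $\|\nabla\zeta\|^2\lesssim\Psi$ and $\|\sqrt\rho\,D\zeta\|^2\lesssim\Lambda^2\Psi$.

Applying $D$ to (4.7) and (4.2) gives

$$\rho D\ddot u=\operatorname{div}\big(\nabla\ddot u-(D^2P)I+R_2\big),\qquad D\dot h=\Delta\dot h+R_3,$$

where

$$
\begin{aligned}
|R_2|\lesssim{}&(|\nabla\dot u|+|\nabla u|^2)(|\nabla u|+|P|+|\nabla d|^2)+|\nabla u||DP|+|\nabla h|^2+|\nabla\dot h||\nabla d|,\\
|R_3|\lesssim{}&|\nabla^2\dot u||\nabla d|+(|\nabla\dot u|+|\nabla u|^2)|\nabla^2d|+|\nabla^2u|(|\nabla h|+|\nabla u||\nabla d|)\\
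&+|\nabla u||\nabla^2h|+|f'(d)||\dot h|+|f''(d)||h|^2.
\end{aligned}
$$

By (4.9), (4.10) and Hölder's inequality,

$$\|R_2\|^2+\|R_3\|^2\lesssim\Lambda^2\Psi+(\Psi Z)^{1/2}.$$

Test the two equations with $\psi$ and $-\Delta\dot h$, and differentiate $\|\nabla\dot u\|^2$. This gives

$$
\begin{aligned}
\tfrac12\tfrac d{dt}\|\sqrt\rho\,\psi\|^2&=-\int(\nabla\ddot u+R_2):\nabla(\ddot u-\zeta)-\int\rho D\zeta\cdot\psi,\\
\tfrac12\tfrac d{dt}\|\nabla\dot h\|^2&\le-\|\Delta\dot h\|^2+C\Lambda\Psi+\|R_3\|\|\Delta\dot h\|,\\
\tfrac12\tfrac d{dt}\|\nabla\dot u\|^2&\le(\Psi Z)^{1/2}+C\Lambda\Psi.
\end{aligned}
$$

Hence $\Psi'+Z\le C\Lambda^2\Psi$.

Testing (4.7) with $\psi$ gives $|\int\rho\ddot u\cdot\psi|\lesssim\Lambda(Z^{1/2}+\Psi^{1/2})$. Also $\|\nabla\dot h\|^2\le\Lambda Z^{1/2}$. It follows that $\Psi\lesssim\Lambda^2+\Lambda Z^{1/2}$. With $s=t-\tau$, we conclude that

$$(s^2\Psi)'+\tfrac12s^2Z\le C\Lambda^2(1+s^2\Psi).$$

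Gronwall's inequality, (4.9) and (4.10) finish the proof. ∎

### 4.2 Smooth solutions

The next lemma is classical positive-density theory. A cutoff in time avoids compatibility conditions at the boundary.

**Lemma 9.** *Let $\rho_0,d_0\in C^\infty(\overline\Omega)$ with $0<\rho_0\le M$ on $\overline\Omega$, and let $u_0\in C_c^\infty\cap V$. There are solutions of (1.1), smooth on $\overline\Omega\times[0,\infty)$, with $0<\rho\le M$ and $d=d_0$ on $\partial\Omega$, whose initial values are arbitrarily close to $(\rho_0,u_0,d_0)$ in $L^2\times L^2\times H^1$. Their value of $X(0)$ is at most twice that of the given data.*

*Proof.* Let $0\le\chi(t)\le1$ be smooth, zero near $t=0$, and equal to $1$ for $t\ge\delta$. Keep the director equation, and replace the other two evolution equations by

$$\rho_t+\chi u\cdot\nabla\rho=0,\qquad\rho(u_t+\chi u\cdot\nabla u)-\Delta u+\nabla P=-(\nabla d)^T\Delta d.$$

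The energy identity is unchanged.

Use the semi-Galerkin scheme in the eigenfunctions of the Stokes operator $\mathcal A$, as in [DQS, §5] and [AKM]. Test with $u_t$ and with a small multiple of $\mathcal Au$, and add (4.6). Since $\rho\ge\min\rho_0$, the norm $\|u\|$ is bounded, and

$$\|u\cdot\nabla u\|^2+\|(\nabla d)^T\Delta d\|^2+\|\nabla d\|_4^2\|\nabla u\|_4^2\lesssim X\big(\|u\|_{H^2}+\|\nabla h\|+X\big).$$

We obtain

$$X'+c\big(\|u_t\|^2+\|u\|_{H^2}^2+\|\nabla h\|^2\big)\le CX^2,$$

with constants depending on the data but not on $\chi$. Since $X$ is bounded in $L^1(0,T)$, there is a global limit solution with $u\in H^1L^2\cap L^2H^2$ and $d\in H^1L^2\cap L^\infty H^2$. These bounds are uniform in $\chi$. Hence the state at time $\delta$ tends to the data in $L^2\times L^2\times H^1$ as $\delta\to0$, and $X(\delta)\le2X(0)$ for small $\delta$.

It remains to prove smoothness for $t>0$. Write $W^{2,1}_r=W^{1,r}L^r\cap L^rW^{2,r}$. Maximal regularity for the heat equation gives $d\in W^{2,1}_r$ for all $r<\infty$. So $v=u-u_0$ solves

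$$Mv_t-\Delta v+\nabla P=(1-\rho/M)Mv_t+g,\qquad v(0)=0,\qquad g\in L^3(Q).$$

For the constant-coefficient operator on the left, the map from the source to $Mv_t$ has norm at most $1$ on $L^2(Q)$ and is bounded on $L^3(Q)$ [GS]. Moreover $\|1-\rho/M\|_\infty<1$. Riesz–Thorin interpolation and a Neumann series (Meyers' argument) give $u\in W^{2,1}_q$ for some $q>2$. Therefore $u$ is bounded, $\nabla u\in L^2L^\infty$, and $\rho$ is Lipschitz.

The usual parabolic bootstrap now applies. Time difference quotients of $d$, and then of $u$, solve the linearized equations with sources bounded in $L^q$ and $L^2$, respectively. This gives $d_t\in W^{2,1}_q$ and $u_t\in W^{2,1}_2$ away from $t=0$. The stationary Laplace and Stokes estimates recover the corresponding space derivatives. Repeating the argument on the time-differentiated equations gives $\partial_t^j(u,d)\in L^2(\tau,T;H^{2k-2j})$ for all $j\le k$ and $\tau>0$. At each step the transport equation passes the regularity of $u$ to $\rho$, because $\chi u$ vanishes near $t=0$.

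Finally, move the time origin to $\delta$. ∎

### 4.3 Passage to the limit

**Proposition 10.** *For data (1.2) there is a weak solution satisfying (4.1) a.e., the bounds (4.4) and Theorem 2(a). It satisfies the energy equality between positive times, and*

$$E(t)\le\tfrac12\|v_0\|^2+\int\tfrac12|\nabla d_0|^2+F(d_0).\tag{4.11}$$

*For the data of Theorem 2(d), it can be chosen with $u\in L^2(0,T;H^2)$.*

*Proof.* Choose smooth positive $\rho_0^n\to\rho_0$ boundedly a.e. Choose smooth $d_0^n\to d_0$ in $H^1$, with traces converging in $H^{3/2}$. Define $\hat u^n\in H$ by

$$\int\rho_0^n\hat u^n\cdot\varphi=\int\sqrt{\rho_0^n}\,v_0\cdot\varphi\qquad\text{for all }\varphi\in H.$$

Then $\|\sqrt{\rho_0^n}\,\hat u^n\|\le\|v_0\|$. Approximate $\hat u^n$ in $L^2$ by smooth compactly supported divergence-free fields and apply Lemma 9, with errors at most $1/n$. We obtain smooth solutions for which Lemmas 7 and 8 hold uniformly.

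On each interval $[\tau,T]$, $u^n$ is bounded in $L^\infty W^{2,r}\cap H^1L^2$, and $\dot u^n,d^n,h^n$ are bounded in $L^\infty H^2\cap H^1L^2$. By interpolation, $u^n,\nabla u^n,\dot u^n$ are uniformly Hölder continuous on $\overline\Omega\times[\tau,T]$. Along a subsequence:

- $u^n,\nabla u^n,\dot u^n$ converge uniformly on each such set;
- $d^n,h^n$ converge in $C([\tau,T];H^1)$;
- $d^n$ converges in $C([0,T];L^2)$, since $d_t^n$ is bounded in $L^2L^{3/2}$;
- $\rho^n(t)$ converges weakly-$*$ for every $t$, since $\rho_t^n$ is bounded in $L^\infty H^{-1}$.

The equations, the estimates and the energy equality therefore pass to the limit for positive times. In the weak formulations, the contribution of $(0,\tau)$ is $O(\tau^{1/2})$ uniformly in $n$, by the energy bound. So the limit has the required initial data.

For the data of Theorem 2(d), approximate $u_0$ in $V$ and $d_0$ in $H^2$ instead, and use $\int Y\lesssim X(0)$. ∎

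## 5. Uniqueness: proof of Theorem 1

Let $(\rho,u,d)$ be the solution from Proposition 10. Let $(\bar\rho,\bar u,\bar d)$ be any weak solution with the same data. Constants may depend on both solutions and on $T$. Put

$$\theta=\bar\rho-\rho,\qquad w=\bar u-u,\qquad\eta=\bar d-d,\qquad\xi=\nabla\Delta_D^{-1}\theta,$$

where $\Delta_D$ is the Dirichlet Laplacian. Thus $\theta=\operatorname{div}\xi$. By (4.4) and (4.5), $t\|\nabla u\|^2+t\|d\|_{H^2}^2\lesssim1$, and

$$a=1+\|\nabla u\|^2+\|d\|_{H^2}^2+\|\bar d\|_{H^2}^2+t\|u\|_{H^2}^2+t^2\|u\|_{W^{2,3}}^2+t^2\|\nabla\dot u\|^2$$

belongs to $L^1(0,T)$. Inequality (2.5) with $r=\ell$ gives

$$t\|\nabla u\|_\infty^2\lesssim\ell a.\tag{5.1}$$

We shall show that the following quantity vanishes:

$$z(t)=t^{1/2}\|\sqrt{\bar\rho}\,w\|^2+\mu\|\nabla\eta\|^2+t^{-3/2}\|\xi\|^2.$$

**Step 1: $z$ is polynomially small.** We have $\theta_t=-\operatorname{div}(\bar\rho\bar u-\rho u)$ with flux in $L^\infty L^2$, and $\theta$ is bounded. So $\xi$ is Lipschitz in time with values in $L^2$, and

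$$\|\xi(t)\|\lesssim t,\qquad\|\xi(t)\|_{H^1}\lesssim1.\tag{5.2}$$

By (2.4), for $v\in H^1_0$ and $r\ge4$,

$$\big\||v||\xi|\big\|^2\lesssim\|\nabla v\|^2\big(r\|\xi\|^2+e^{-r}\big).\tag{5.3}$$

Taking $r=2\ell$ gives

$$\int\bar\rho|u|^2=\int\rho|u|^2-\int\xi\cdot\nabla|u|^2\lesssim1+\ell^{1/2}t\|\nabla u\|^2\lesssim\ell^{1/2}.$$

Together with the energy bounds, this proves $z(t)\lesssim t^{1/4}$.

Fix $K$ so large that $L=\log(K/z(t))$ satisfies

$$L\ge4,\qquad\ell\le4L\tag{5.4}$$

for a.e. $t$ with $z(t)>0$. Define

$$\omega(z)=z\log(K/z)\log\log(K/z),\qquad\omega(0)=0,\qquad I(t)=\int_0^ta\,\omega(z).$$

The function $\omega$ is increasing on $[0,Ke^{-4}]$, and $\int_{0+}dz/\omega=\infty$. Since $z$ is bounded, $I$ is finite.

**Step 2: the equation for $w$.** Let $\bar\sigma$ be the tensor $\sigma$ built from $\bar d$. Define

$$\langle G,\varphi\rangle=-\int\theta\,\dot u\cdot\varphi-\int\bar\rho\,(w\cdot\nabla u)\cdot\varphi+\int(\bar\sigma-\sigma):\nabla\varphi,$$

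and call the three parts $G_1,G_2,G_3$. They vanish at times when $z(t)=0$, so assume $z(t)>0$.

Since $\langle G_1,\varphi\rangle=\int\xi\cdot\nabla(\dot u\cdot\varphi)$, inequality (5.3) with $v=\varphi$ and $v=\dot u$ gives

$$\|G_1\|_{V'}^2\lesssim\|\nabla\dot u\|^2\big(r\|\xi\|^2+e^{-r}\big).$$

Choose $r=L+2\ell$. Then $r\le9L$ and $e^{-r}\lesssim t^2z$, so

$$t^{1/2}\|G_1\|_{V'}^2\lesssim t^2\|\nabla\dot u\|^2Lz\le aLz.$$

For $G_2$, apply (2.4) with $g=|\varphi|$, $k=|\nabla u|$ and $r=\ell$:

$$t^{1/2}\|G_2\|_{V'}^2\lesssim t^{1/2}\|\sqrt{\bar\rho}\,w\|^2\big(\ell\|\nabla u\|^2+t\|u\|_{H^2}^2\big)\lesssim aLz.$$

For $G_3$, let $0<\delta<1$. Apply (2.4) with $g=|\nabla d|+|\nabla\bar d|$, $k=|\nabla\eta|$ and $r=4+\log(\ell/\delta)$. Since $\|g\|\lesssim1$ and $t^{1/2}=\ell\mu$,

$$t^{1/2}\|G_3\|_{V'}^2\lesssim r\ell a\,\mu\|\nabla\eta\|^2+\delta\mu\|\Delta\eta\|^2.$$

By (5.4), these bounds combine to

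$$t^{1/2}\|G\|_{V'}^2\le C_\delta\,a\,\omega(z)+C\delta\,\mu\|\Delta\eta\|^2,\tag{5.5}$$

with $C$ independent of $\delta$. In particular, $t^{1/4}G\in L^2V'$ and $G\in L^1V'$.

We now verify (3.1) with coefficients $(\bar\rho,\bar u)$. Let $\varphi$ be a test function as in (1.3). Test the continuity equation for $\bar\rho$ on $(\tau,T)$ with the $C^1$ function $u\cdot\varphi$. Using $u_t+\bar u\cdot\nabla u=\dot u+w\cdot\nabla u$ and (4.1), we get

$$\int_\tau^T\!\!\int-\bar\rho u\cdot(\varphi_t+\bar u\cdot\nabla\varphi)+(\nabla u-\sigma):\nabla\varphi=\int(\bar\rho u\cdot\varphi)(\tau)-\int_\tau^T\langle G_1+G_2,\varphi\rangle.$$

By (5.2), $|\int(\theta u\cdot\varphi)(\tau)|\lesssim\tau\|\nabla u(\tau)\|\to0$. Together with (1.3) for $(\rho,u,d)$, this shows that the boundary term tends to $\int\sqrt{\rho_0}\,v_0\cdot\varphi(0)$. Let $\tau\to0$ and subtract the result from (1.3) for the barred solution. This gives (3.1).

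Let $W(\tau)$ denote the left side of (3.2), with density $\bar\rho$. Lemma 5 and (5.5) yield

$$W(t)\le C_\delta I(t)+C\delta\int_0^t\mu\|\Delta\eta\|^2.\tag{5.6}$$

**Step 3: the director.** We have

$$\eta_t+\bar u\cdot\nabla\eta-\Delta\eta=-w\cdot\nabla d-\big(f(\bar d)-f(d)\big).$$

Inequality (2.4) with $r=\ell$ gives

$$\|w\cdot\nabla d\|^2\lesssim\|\nabla w\|^2\big(\ell\|\nabla d\|^2+t\|d\|_{H^2}^2\big)\lesssim\ell\|\nabla w\|^2.$$

Also $\|f(\bar d)-f(d)\|\lesssim\|\eta\|_4\lesssim\|\nabla\eta\|$. Since $\mu\ell=t^{1/2}$, Lemma 6 gives, for a.e. $t$,

$$\mu\|\nabla\eta\|^2+\int_0^t\mu\|\Delta\eta\|^2\lesssim W(t)+I(t).\tag{5.7}$$

**Step 4: the density.** We have $\theta_t+\operatorname{div}(\theta u+\bar\rho w)=0$. Since $\xi$ is a gradient with divergence $\theta$,

$$\tfrac12\tfrac d{dt}\|\xi\|^2=-\int(\theta u+\bar\rho w)\cdot\xi=\int\nabla u:\xi\otimes\xi-\int\bar\rho w\cdot\xi.$$

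For $y=t^{-3/2}\|\xi\|^2$, Young's inequality gives

$$y'+\frac{3y}{2t}\le2\|\nabla u\|_\infty y+2t^{-3/4}\|\bar\rho w\|\sqrt y\le\frac{3y}{2t}+t\|\nabla u\|_\infty^2y+2t^{-1/2}\|\bar\rho w\|^2.$$

By (5.2), $y(0+)=0$. Using (5.1) and (5.4), we obtain

$$y(t)\lesssim I(t)+W(t).\tag{5.8}$$

**Step 5: conclusion.** Insert (5.7) into (5.6) and fix $\delta$ small. Since $W$ is finite, we get $W\lesssim I$. Then (5.7) and (5.8) give

$$z(t)\le C\int_0^ta\,\omega(z)\qquad\text{for a.e. }t.$$

Osgood's lemma yields $z=0$, so $\bar\rho=\rho$ and $\bar d=d$. Moreover $W\lesssim I=0$. Hence $\nabla w=0$, and $\bar u=u$ also on the vacuum set. ∎

## 6. Proof of Theorem 2

**(a)** This follows from Proposition 10 and Theorem 1.

**(b)** Identity (1.3) is unchanged when $v_0$ is replaced by $\Pi v_0$. By uniqueness, (4.11) therefore holds with $\Pi v_0$ in place of $v_0$.

As $t\to0$, we have $d(t)\rightharpoonup d_0$ in $H^1$, and hence $\int F(d(t))\to\int F(d_0)$. Let $v$ be any weak limit point of $\sqrt\rho\,u(t)$ in $L^2$. Since $\sqrt{\rho(t)}\to\sqrt{\rho_0}$ in $L^2$, identity (1.3) gives $\Pi v=\Pi v_0$. Thus

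$$\|v\|^2=\|\Pi v_0\|^2+\|v-\Pi v_0\|^2.$$

Lower semicontinuity and (4.11) force $v=\Pi v_0$, together with convergence of both norms. This proves the strong convergence. Letting $s\to0$ in the energy equality on $[s,t]$ completes the proof of (b).

**(c)** Let $\Phi(s;t,x)$ be the trajectory of $u$ through $x$ at time $t$. For $s,t>0$, the map $\Phi(s;t,\cdot)$ is a measure-preserving $C^1$ diffeomorphism, and $\rho(t)=\rho(s)\circ\Phi(s;t,\cdot)$.

We have $\|u\|_\infty\lesssim\|u\|^{1/2}\|u\|_{H^2}^{1/2}\lesssim t^{-3/4}$. So trajectories extend to $s=0$ and move by $O(s^{1/4})$ during $[0,s]$. Since $\rho(s)\to\rho_0$ in $L^1$ and $\rho_0$ is continuous, it follows that $\rho(t)=\rho_0\circ\Phi(0;t,\cdot)$.

By (5.1) and the Cauchy–Schwarz inequality, for $s<\tau$,

$$\int_s^T\|\nabla u\|_\infty\le C\ell(s)\Big(\int_0^\tau a\Big)^{1/2}+C_\tau.$$

Given $\varepsilon>0$, take $\tau$ small. Then, for all $s,t\in(0,T]$,

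$$|\Phi(0;t,x)-\Phi(0;t,x')|\le C_\varepsilon s^{-\varepsilon}|x-x'|+Cs^{1/4}.$$

The choice $s=|x-x'|^4$ shows that $\Phi(0;t,\cdot)$ is bounded in $C^{1-4\varepsilon}$. This proves the claim about $\rho$. Since $\rho$ is constant along trajectories, it is also Hölder continuous in time.

For $t\ge\tau>0$, the function $d_t-\Delta d$ is bounded in every $L^r$. Interior parabolic $L^r$ estimates make $\nabla d$ locally Hölder continuous. Schauder estimates then do the same for $d_t$ and $\nabla^2d$. By (a), the right side of

$$-\Delta u+\nabla P=-\rho\dot u-(\nabla d)^T\Delta d$$

is now locally Hölder continuous in $Q$.

Interior Schauder estimates for the stationary Stokes system bound $u(t)$ in $C^{2+\gamma}_{\rm loc}(\Omega)$ for some $\gamma>0$, locally uniformly in $t$. Interpolation with the Hölder continuity of $\nabla u$ in time shows that $\nabla^2u$ is locally Hölder continuous in $Q$. The equation gives the same for $\nabla P$, and hence for $\nabla p$.

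**(d)** By Proposition 10 and uniqueness, $u\in L^2H^2$. Inequality (2.5) with $r=2\ell$ gives

$$\|\nabla u\|_\infty\lesssim\ell^{1/2}\|u\|_{H^2}+t\|u\|_{W^{2,3}}\in L^1(0,T).$$

Hence $\Phi(0;t,\cdot)$ is a diffeomorphism of $\Omega$, and it is $C^1$ in $(x,t)$ for $t>0$. Therefore $\rho=\rho_0\circ\Phi(0;t,\cdot)\in C^1(Q)$. The Schauder argument in (c) uses only local Hölder continuity of $\rho$, so the solution is classical. ∎
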